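\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand*\axiomfont[1]{\textsf{\textup{#1}}}
\newcommand{\zfc}{\axiomfont{ZFC}}
\newcommand{\gch}{\axiomfont{GCH}}
\newcommand{\sch}{\axiomfont{SCH}}
\newcommand{\REF}{\axiomfont{REF}}
\newcommand{\R}{\axiomfont{R}}
\renewcommand{\restriction}{\mathbin\upharpoonright}
\renewcommand{\mid}{\mathrel{|}\allowbreak}
\newcommand{\cat}{{}^\smallfrown}
\def\br{\blacktriangleright}
\def\s{\subseteq}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rng}{Im}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\add}{Add}
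\DeclareMathOperator{\col}{Col}
\DeclareMathOperator{\ob}{Ob}
\DeclareMathOperator{\mc}{mc}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\bl}{bl}

\title[Reflection everywhere, SCH nowhere]{Stationary reflection everywhere\\and the total failure of SCH}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that stationary reflection at all regular cardinals is compatible with the failure of the Singular Cardinal Hypothesis at all singular strong limit cardinals.
The model is obtained by a Prikry-type forcing of inaccessible length, built from superstrong extenders with a common target.

{\bf Theorem.} If a huge cardinal is consistent, then so is the conjunction of the following.
For every singular strong limit $\lambda$, $2^\lambda$ is weakly inaccessible.
For all regular $\sigma,\mu$ with $\sigma^+<\mu$, any finitely many stationary subsets of $E^\mu_{\le\sigma}$ reflect simultaneously.
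For every singular $\chi$, any fewer than $\cf(\chi)$ stationary subsets of $\chi^+$ reflect simultaneously.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

By Easton's theorem, $\zfc$ says very little about the continuum function at regular cardinals.
Singular cardinals behave differently.
For a singular strong limit $\lambda$, the \emph{Singular Cardinal Hypothesis} ($\sch$) at $\lambda$ is the equation $2^\lambda=\lambda^+$.
Large cardinals are needed to violate it, and many forms of compactness imply it.
Solovay \cite{Sol} proved that it holds above a strongly compact cardinal,
and his argument only needs that every $\cf(\lambda)$ many stationary subsets of $\lambda^+$ reflect simultaneously.
Shelah \cite{Sh794} derived $\sch$ from the reflection of stationary sets of countable sets.
This raises the question of how much reflection a universe can have without being driven to $\sch$.

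Each side of this question has a well-known global form.
On the side of compactness, Magidor \cite{Mag} produced a model in which every stationary subset of $\aleph_{\omega+1}$ reflects,
and Shelah \cite{Sh351} proved the consistency of the following principle.
\begin{itemize}
\item[$\REF$:] For all infinite regular $\sigma,\mu$ with $\sigma^+<\mu$, every stationary subset of $E^\mu_\sigma$ reflects.
\end{itemize}
On the side of cardinal arithmetic, Foreman and Woodin \cite{FW} constructed a model in which $\gch$ fails at every infinite cardinal.
In particular, $\sch$ fails there at every singular strong limit.

The work on combining the two sides has been local.
It began with Sharon's thesis \cite{Sharon}.
Poveda, Rinot and Sinapova \cite{PRS1,PRS2} developed an iteration theory for Prikry-type forcing,
and used it to get a strong limit $\lambda$ of countable cofinality such that $2^\lambda>\lambda^+$ and finitely many stationary subsets of $\lambda^+$ always reflect simultaneously.
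Ben-Neria, Hayut and Unger \cite{BHU} obtained this by other means, along with its analogue for uncountable cofinality,
and Gitik \cite{Git22} gave a direct construction using overlapping extenders.
Reflection and the failure of $\sch$ were later combined at $\aleph_\omega$ in \cite{PRS3},
and at $\aleph_{\omega_1}$ by Benhamou and Sinapova \cite{BS}.
Each of these models is built around one singular cardinal.

Here we show that $\REF$ and the total failure of $\sch$ can hold together.

\begin{theorem}\label{main}
Suppose that there is a huge cardinal. Then, in some forcing extension, there is an inaccessible cardinal $\Omega$ such that $V_\Omega$ satisfies all of the following:
\begin{enumerate}
\item For every singular strong limit $\lambda$, $2^\lambda$ is weakly inaccessible. In particular, $2^\lambda>\lambda^+$;
\item For all infinite regular $\sigma,\mu$ with $\sigma^+<\mu$, every finite collection of stationary subsets of $E^\mu_{\le\sigma}$ reflects simultaneously. In particular, $\REF$ holds;
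\item For every singular $\chi$, every collection of fewer than $\cf(\chi)$ stationary subsets of $\chi^+$ reflects simultaneously.
\end{enumerate}
\end{theorem}

\begin{remark}
The bounds in the theorem are sharp.
The requirement $\sigma^+<\mu$ is needed, since $E^{\sigma^+}_\sigma$ never reflects.
By Solovay's argument (see \cite[Corollary~5.4]{PRS1}), Clause~(1) implies that for every singular strong limit $\lambda$,
every stationary subset of $\lambda^+$ has $\cf(\lambda)$ many stationary subsets that do not reflect simultaneously.
So Clause~(3) gives the largest possible amount of simultaneous reflection, at all of these cardinals at once.
\end{remark}

Let us say a few words about the proof.
The usual tool for violating $\sch$ on a club is Radin forcing.
It singularizes regular cardinals $\lambda$ while preserving $\lambda^+$, and then the ordinals of former cofinality $\lambda$ form a non-reflecting stationary subset of $\lambda^+$.
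The iteration scheme of \cite{PRS2} removes non-reflecting sets at one cardinal, but we would have to do so at a proper class of them.
We therefore use a forcing that changes no cofinalities, and after which nothing has to be removed.

Our poset is a variant of Gitik's forcing with overlapping extenders \cite{Git19}, written with Merimovich's measures \cite{Mer}; see also \cite{BHU,Jir}.
The new feature is that all the extenders are superstrong, have the same target, and cohere.
As a result, the part of the forcing below an activated coordinate is always the same poset, no matter which object was used to activate it.
This makes it easy to run the forcing through an inaccessible number of coordinates.
It also makes the power function jump from each coordinate to the next, so that the only uncountable strong limit cardinals are the limits of coordinates.

The proof of reflection draws on several sources.
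We trace a name for a stationary set to the Cohen part of the forcing, following \cite[\S5]{PRS1}.
That overlapping extenders can yield reflection at the successor of their supremum with no further iteration is an insight of \cite{BHU,Git22}.
The ground model is prepared by the method of \cite{Mag,Sh351},
arranged so that the extenders survive and reflection is indestructible under the posets that we shall meet.

\subsection{Notation and conventions}
A condition $p$ is stronger than $q$ iff $p\le q$.
The set of $\alpha<\mu$ of cofinality $\sigma$ is $E^\mu_\sigma$, and $E^\mu_{\le\sigma}$, $E^\mu_{<\sigma}$ have the obvious meaning.
A collection $\mathcal S$ of subsets of $\mu$ \emph{reflects simultaneously} iff there is $\gamma<\mu$ of uncountable cofinality such that $S\cap\gamma$ is stationary in $\gamma$ for all $S\in\mathcal S$.
A poset is \emph{$\rho$-closed} iff its decreasing sequences of length less than $\rho$ have lower bounds.
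An \emph{embedding} is an elementary embedding of the universe into a transitive class, induced by an extender.
Our references for iterations and for lifting embeddings are \cite{Cum,Kan}.
We shall use the following consequence of the $\Delta$-system lemma:
among any $(2^\chi)^+$ functions of size at most $\chi$ with values in an infinite cardinal $\chi$, two are compatible.

\section{Preparing the ground model}\label{prep}

\begin{definition}
An inaccessible cardinal $\Theta$ is \emph{rich} iff for every $A\s V_\Theta$,
there is an embedding $j:V\to M$ such that $j(\crit(j))=\Theta$, $V_\Theta\s M$ and $A\in\rng(j)$.
\end{definition}

Let $j$ and $A$ be as above, and put $a:=\crit(j)$.
Then $A=j(A\cap V_a)$ and $(V_a,\in,A\cap V_a)\prec(V_\Theta,\in,A)$.
We may assume that every element of $M$ has the form $j(F)(x)$, where $x\in V_\Theta$ and $F$ is a function on $V_a$.
By coding, we may put any fewer than $\Theta$ subsets of $V_\Theta$ into the range of $j$, and make $a$ larger than any given ordinal below $\Theta$.
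In particular, a rich cardinal is Mahlo.

\begin{lemma}\label{huge}
A huge cardinal $\Theta$ is rich, and it is a limit of cardinals that are supercompact in $V_\Theta$.
\end{lemma}
\begin{proof}
Let $j:V\to M$ witness that $\Theta$ is huge.
The extender of length $j(\Theta)$ derived from $j$ belongs to $M$.
The ultrapower of $M$ by it contains $V_{j(\Theta)}$, and the ultrapower map agrees with $j$ on $V_{\Theta+1}$.
So, for every $A\s V_\Theta$, $M$ satisfies the instance of richness of $j(\Theta)$ for the set $j(A)$.
By elementarity, $\Theta$ is rich.
The second assertion follows by reflection, since $\Theta$ is supercompact in $V_{j(\Theta)}=(V_{j(\Theta)})^M$.
\end{proof}

Let $\rho$ be an infinite cardinal.
Recall the game in which two players, Odd and Even, build a decreasing sequence $\langle t_i\mid i\le\rho\rangle$ in a poset.
Even moves at all even stages, including the limit ones, and opens with the trivial condition.

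\begin{definition}
A poset is \emph{$\rho$-tame} iff Even has a strategy in this game that always provides a legal move,
and whose move at every limit stage is a greatest lower bound of the earlier moves.
\end{definition}

A $\rho$-tame poset adds no new $\rho$-sequences of ordinals.
Cohen posets and L\'evy collapses that are $\rho^+$-closed are $\rho$-tame, and so are their full-support products.
An iteration of $\rho$-tame posets is $\rho$-tame, provided that inverse limits are taken at all stages of cofinality at most $\rho$, and direct or inverse limits elsewhere.
Indeed, Even follows the given strategies coordinatewise, starting at each coordinate when it enters the support,
and a coordinatewise greatest lower bound is a greatest lower bound.

An ordinal $\gamma$ is \emph{approachable} with respect to a sequence $\vec x$ iff it has a cofinal subset of order-type $\cf(\gamma)$
whose proper initial segments all belong to $\{x_\beta\mid\beta<\gamma\}$.
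A subset $S$ of a regular cardinal $\mu$ is \emph{approachable} iff there are a sequence $\langle x_\beta\mid\beta<\mu\rangle$ of bounded subsets of $\mu$ and a club in $\mu$
such that every limit ordinal of $S$ in that club is approachable with respect to the sequence.

\begin{fact}[Shelah \cite{Sh108}; see also \cite{Eis}]\label{shelah}
Suppose that $\rho<\mu$ are regular and that $E^\mu_{<\rho}$ is approachable.
Then every $\rho$-closed forcing preserves the stationarity of every stationary subset of $E^\mu_{<\rho}$.
\end{fact}

For a singular strong limit $\chi$, let $\mathbb A_\chi$ consist of all pairs $(c,\vec x)$ such that
$c$ is a closed bounded subset of $\chi^+$ containing $0$,
$\vec x=\langle x_\beta\mid\beta<\max(c)\rangle$ is a sequence of bounded subsets of $\chi^+$,
and every limit point of $c$ is approachable with respect to $\vec x$.
The ordering is end-extension.

\begin{lemma}\label{ap}
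$\mathbb A_\chi$ is $\rho$-tame for all $\rho<\chi$. It adds no new $\chi$-sequences of ordinals, and it forces that $\chi^+$ is approachable.
\end{lemma}
\begin{proof}
At a successor stage, Even lengthens $\vec x$ so that it lists every subset of the set of maxima of the earlier moves, and adds one new point to $c$.
This is possible since $2^\rho<\chi$.
At a limit stage, the supremum of the maxima is then approachable.
So the union of the earlier moves, with this supremum added to $c$, is a condition, and it is their greatest lower bound.
The rest follows, as $\chi$ is singular.
\end{proof}

We now isolate the form of reflection that we need.

\begin{definition}\label{defR}
$\R(\Theta)$ is the following assertion. Suppose that:
\begin{itemize}
\item $\rho<\mu<\Theta$ are regular, and $\rho$ is a successor cardinal;
\item $\mathbb C=\mathbb C'\times\add(\rho,\theta)$, where $\mathbb C'\in V_\Theta$ is $\rho$-tame and $\theta<\Theta$;\footnote{Either factor may be trivial.}
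\item $H$ is $\mathbb C$-generic, $\mathbb Q\in V_\Theta$ is a poset, and, in $V[H]$, $\mu$ is regular and $\mathbb Q$ has the $\rho$-cc;
\item in $V[H]$, $s\in\mathbb Q$ forces that $\dot T_i$ is a stationary subset of $(E^\mu_{<\rho})^V$ for every $i<\rho$.
\end{itemize}
Then, in $V[H]$, there is $\gamma\in E^\mu_\rho$ such that $s$ forces that $\dot T_i\cap\gamma$ is stationary in $\gamma$ for every $i<\rho$.
\end{definition}

\begin{theorem}\label{ground}
Suppose that $\Theta$ is huge. Then there is a forcing extension in which $\Theta$ is rich, $\gch$ holds below $\Theta$, and $\R(\Theta)$ holds.
\end{theorem}
\begin{proof}
Denote the ground model by $V_0$.
Let $\langle\chi_\xi\mid\xi<\Theta\rangle$ be the continuous sequence in which $\chi_0=\omega$ and $\chi_{\xi+1}$ is the least cardinal above $\chi_\xi$ that is supercompact in $V_\Theta$.
We define an iteration $\langle\mathbb B_\xi\mid\xi\le\Theta\rangle$.
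Take direct limits at $\Theta$ and at those limit $\xi$ for which $\chi_\xi$ is inaccessible, and inverse limits elsewhere.
In the extension by $\mathbb B_\xi$, let $\rho_\xi:=\chi_\xi$ if $\xi$ is a successor ordinal, and $\rho_\xi:=\chi_\xi^+$ otherwise.
At stage $\xi$, first force with $\mathbb A_{\chi_\xi}$ in case $\chi_\xi$ is singular, and then force with $\col(\rho_\xi,{<}\chi_{\xi+1})$.

Let $B$ be $\mathbb B_\Theta$-generic, let $B_\xi$ be its restriction to $\mathbb B_\xi$, and put $V:=V_0[B]$.
As usual, $\mathbb B_{\xi+1}$ has size $\chi_{\xi+1}$ and the $\chi_{\xi+1}$-cc,
and every quotient $\mathbb B_\zeta/B_{\xi+1}$ is $\rho_\xi$-tame.
As $\Theta$ is Mahlo, $\mathbb B_\Theta$ has the $\Theta$-cc.
It follows that, in $V$, $\Theta$ is inaccessible, the infinite successor cardinals below it are exactly the $\rho_\xi$'s,
$(\rho_\xi)^+=\chi_{\xi+1}$, and $2^{<\rho_\xi}=\rho_\xi$.
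In particular, $\gch$ holds below $\Theta$.

Note also that, in $V$, $E^\mu_{<\rho}$ is approachable for all regular $\rho<\mu<\Theta$.
If $\mu$ is the successor of a singular cardinal, this is by Lemma~\ref{ap}.
Otherwise, $\beta^{<\rho}<\mu$ for all $\beta<\mu$, and any enumeration of $[\mu]^{<\rho}$ is a witness.

\begin{claim} $\Theta$ is rich in $V$.
\end{claim}
\begin{proof}
Given $A\s V_\Theta$, fix a name $\dot A\s(V_\Theta)^{V_0}$ for it.
By Lemma~\ref{huge}, fix a witness $j:V_0\to M$ to richness whose range contains $\dot A$, $\langle\chi_\xi\mid\xi<\Theta\rangle$ and $\langle\mathbb B_\xi\mid\xi<\Theta\rangle$.
Put $a:=\crit(j)$. Then $\chi_a=a$ and $j(\mathbb B_a)=\mathbb B_\Theta$, so $j$ lifts to $j:V_0[B_a]\to M[B]$.
As $\rho_a=a^+$, the quotient $\mathbb B_\Theta/B_a$ is $a$-tame.
Every element of $M[B]$ has the form $j(F)(x)$ for a function $F$ whose domain has size $a$.
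Hence the pointwise image of the generic for this quotient generates an $M[B]$-generic filter,
and $j$ lifts, inside $V$, to an embedding of $V$.
Its target model includes $(V_\Theta)^V$, and $A$ is the image of the interpretation of $\dot A\cap(V_a)^{V_0}$ by $B_a$.
\end{proof}

It remains to verify $\R(\Theta)$, so suppose that we are given objects as in Definition~\ref{defR}.
Fix $\xi$ with $\rho=\rho_\xi$, and put $\kappa:=\chi_{\xi+1}$ and $V_1:=V_0[B_{\xi+1}]$.
For a large enough $\zeta<\Theta$, the models $V[H]$ and $W:=V_0[B_\zeta][H]$ agree up to a rank well above those of $\mu$, $\mathbb C$ and $\mathbb Q$.
So it suffices to work in $W$.
There, $E^\mu_{<\rho}$ is the same set as in $V$, and it is approachable.
Write $W=V_1[L][Y]$, where $L$ is generic for the $\rho$-tame poset $\mathbb T:=(\mathbb B_\zeta/B_{\xi+1})*\dot{\mathbb C}'$, and $Y$ is generic for $\add(\rho,\theta)$.
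We may assume that the underlying sets of $\mathbb T$ and $\mathbb Q$ are ordinals.

In $V_1$, fix a strategy witnessing that $\mathbb T$ is $\rho$-tame.
Let $\mathbb T'$ consist of the partial plays of length less than $\rho$ that follow this strategy and end with a move of Even, ordered by end-extension.
Then $\mathbb T'$ is $\rho$-closed, and the map that sends a play to its last move is a projection to $\mathbb T$.
The quotient $\mathbb T'/L$ is $\rho$-closed as well.
To see this, take the union of a chain of fewer than $\rho$ plays from the quotient.
It lies in $V_1$, so by genericity its moves have a common lower bound in $L$.
Hence their greatest lower bound, which is the next move of Even, belongs to $L$.

Fix $\eta<\Theta$ above the sizes of all the objects mentioned so far,
and an $\eta$-supercompactness embedding $j:V_0\to M$ with critical point $\kappa$.
Let $W'$ be an extension of $W$ by the $\rho$-closed poset
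$$(\mathbb T'/L)\times\col(\rho,[\kappa,j(\kappa)))\times\add(\rho,j(\theta)\setminus j[\theta]).$$
The first factor adds a play $\langle t_i\mid i<\rho\rangle$ that generates $L$.
In $M[B_{\xi+1}]$, the poset $\mathbb T'\times\col(\rho,[\kappa,j(\kappa)))$ is equivalent to its second factor (see \cite[\S14]{Cum}).
So, in $W'$, $j$ lifts to $j:V_1\to M_1$, with $\langle t_i\mid i<\rho\rangle\in M_1$.
The third factor extends $j[Y]$ to a filter $Y^*\in W'$ which is $\add(\rho,j(\theta))$-generic over $M_1$.

As $j\restriction\eta\in M$, the sequence $\langle j(t_i)\mid i<\rho\rangle$ is in $M_1$.
It is a play that follows the image of our strategy, so it has a lower bound in $j(\mathbb T)$.
Forcing over $W'$ below this bound, we get a generic $L^*\supseteq j[L]$, and a lifting
$$j:W\to M^*:=M_1[L^*][Y^*].$$
In $M_1[L^*]$, the poset $\add(\rho,j(\theta))$ has the $\rho^+$-cc, and there are no new $\rho$-sequences over $M_1$.
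Therefore:
\begin{itemize}
\item[$(*)$] every $\rho$-sequence of ordinals in $M^*$ lies in $M_1[Y^*]$, and hence in $W'$.
\end{itemize}
Put $\gamma:=\sup(j[\mu])$. Then $\gamma<j(\mu)$, and by $(*)$, $\gamma$ has cofinality $\rho$ in $M^*$.

\begin{claim}\label{meets} If $T\in W$ is a stationary subset of $E^\mu_{<\rho}$ and $e\in M^*$ is a club in $\gamma$, then $j[T]\cap e\neq\emptyset$.
\end{claim}
\begin{proof}
By $(*)$, we may assume that $e\in W'$.
As $j$ is continuous at points of cofinality less than $\rho$, the set $j^{-1}[e]$ is unbounded in $\mu$ and contains its limit points of cofinality less than $\rho$.
By Fact~\ref{shelah}, $T$ is stationary in $W'$, so it meets this set.
\end{proof}

\begin{claim}\label{reduct} For every $r\le j(s)$ in $j(\mathbb Q)$, there is $s'\le s$ such that $j(s'')$ is compatible with $r$ for all $s''\le s'$.
\end{claim}
\begin{proof}
Otherwise, $\{s''\le s\mid j(s'')\text{ is incompatible with }r\}$ is dense below $s$.
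Both $j\restriction\mathbb Q$ and $\mathbb Q$ belong to $M^*$, so we may pick in $M^*$ a subset $Z$ of this set which is a maximal antichain below $s$.
As $j[Z]$ is an antichain in the $\rho$-cc poset $j(\mathbb Q)$, $|Z|<\rho$.
By $(*)$ and since $W'$ is a $\rho$-closed extension of $W$, $Z\in W$.
So $j[Z]=j(Z)$ is a maximal antichain below $j(s)$, all of whose members are incompatible with $r$. This is a contradiction.
\end{proof}

We claim that, in $M^*$, $j(s)$ forces that $j(\dot T_i)\cap\gamma$ is stationary for every $i<\rho$.
If not, then by the $\rho$-cc, there are $i<\rho$, $r\le j(s)$ and a club $e\in M^*$ in $\gamma$ such that $r$ forces $j(\dot T_i)\cap e=\emptyset$.
Let $s'$ be given by Claim~\ref{reduct}.
The set $T:=\{\alpha\mid\exists s''\le s'\,(s''\Vdash\check\alpha\in\dot T_i)\}$ is stationary in $W$.
By Claim~\ref{meets}, there are $\alpha$ and $s''\le s'$ such that $j(\alpha)\in e$ and $s''\Vdash\check\alpha\in\dot T_i$.
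But $j(s'')$ is compatible with $r$, which is absurd.

As $j(\rho)=\rho$, the conclusion of $\R(\Theta)$ now follows by elementarity.
\end{proof}

\section{A coherent system of measures}

From now on, we work in a model $V$ in which $\Theta$ is rich, $\gch$ holds below $\Theta$, and $\R(\Theta)$ holds.

\begin{definition}
Suppose that $j_a:V\to M_a$ has critical point $a$, $j_a(a)=\Theta$ and $V_\Theta\s M_a$. For $d\in[\Theta]^{\le a}$, let:
\begin{itemize}
\item $\ob_a(d)$ be the set of injective partial functions from $d$ to $a$ of size less than $a$;
\item $\mc_a(d):=(j_a\restriction d)^{-1}$;
\item $\mathcal U_a(d):=\{X\s\ob_a(d)\mid \mc_a(d)\in j_a(X)\}$.
\end{itemize}
\end{definition}

The function $\mc_a(d)$ is in $M_a$, since it is computed from an enumeration of $d$ of length at most $a$ and the image of that enumeration.
Thus $\mathcal U_a(d)$ is an $a$-complete ultrafilter on $\ob_a(d)$, which is a set of size at most $a$.
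For $d\s e$, the map $\nu\mapsto\nu\restriction d$ projects $\mathcal U_a(e)$ to $\mathcal U_a(d)$.
We regard $\mathcal U_a$ as a function on $[\Theta]^{\le a}$, and hence as a subset of $V_\Theta$.
The words ``almost every'' will refer to these ultrafilters.

\begin{lemma}\label{system}
There are an inaccessible $\Omega\le\Theta$, an unbounded $I\s\Omega$, and embeddings $\langle j_a\mid a\in I\rangle$ as above, such that:
\begin{enumerate}
\item $\sup(I\cap a)<a$ for all $a\in I$, and every limit point of $I$ below $\Omega$ is singular;
\item for all $a'<a$ in $I$, $j_a(\mathcal U_{a'}\restriction[a]^{\le a'})=\mathcal U_{a'}$;
\item for all $a<b$ in $I$, $d\in[b]^{\le a}$ and $F:\ob_a(d)\to V_a$, we have $j_a(F)(\mc_a(d))\in V_b$.
\end{enumerate}
\end{lemma}
\begin{proof}
We choose an increasing $\Theta$-sequence of critical points and embeddings by recursion.
At each step, use richness to get an embedding whose critical point is larger than the supremum of the earlier ones,
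and whose range contains, for every earlier $a$, both $\mathcal U_a$ and the function $(d,F)\mapsto j_a(F)(\mc_a(d))$.
The latter is defined on the pairs with $d\in[\Theta]^{\le a}$ and $F:\ob_a(d)\to V_a$, and takes values in $V_\Theta$.
This takes care of Clauses (2) and (3).
Let $\Omega$ be the least regular limit of the chosen critical points, and let $I$ be the set of those below $\Omega$.
\end{proof}

Fix $\Omega$, $I$ and $\langle j_a\mid a\in I\rangle$ for the rest of the paper.

Suppose that $a'\in I$, $d'\in[\Theta]^{\le a'}$, and $\nu$ is an injective ordinal-valued function with $d'\s\dom(\nu)$.
Then $\nu_*(\pi):=\pi\circ\nu^{-1}$ defines a bijection from $\ob_{a'}(d')$ to $\ob_{a'}(\nu[d'])$.
We also write $\nu_*$ for the induced map on subsets.

\begin{definition}
We say that $\nu$ \emph{respects} $(a',d')$ iff $d'\s\dom(\nu)$ and $\nu_*$ carries $\mathcal U_{a'}(d')$ to $\mathcal U_{a'}(\nu[d'])$.
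\end{definition}

This property depends only on $\nu\restriction d'$.

\begin{lemma}\label{respect}
Suppose that $a'<a$ are in $I$, $d\in[\Theta]^{\le a}$ and $d'\in[d]^{\le a'}$. Put $m:=\mc_a(d)$. Then:
\begin{enumerate}
\item $j_a(g)\circ m^{-1}=g$ for every partial function $g$ from $d'$ to $a$, and $m_*(j_a(X))=X$ for every $X\s\ob_{a'}(d')$;
\item almost every $\nu\in\ob_a(d)$ respects $(a',d')$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sets $d'$, $g$, $X$ and $\mathcal U_{a'}(d')$ have size less than $a$, so $j_a$ acts on them pointwise. This gives Clause~(1).
It also shows that $m[j_a(d')]=d'$ and that $m_*$ carries $j_a(\mathcal U_{a'}(d'))$ to $\mathcal U_{a'}(d')$.
By Lemma~\ref{system}(2), the latter is the value of $j_a(\mathcal U_{a'}\restriction[a]^{\le a'})$ at $d'$. Clause~(2) follows.
\end{proof}

\section{The forcing}

Throughout this section, $J$ is a convex subset of $I$, and $b\in I\cup\{\Theta\}$ satisfies $J\s b$.

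\begin{definition}\label{poset}
A condition in $\mathbb P(J,b)$ is a triple
$$p=(u,\langle f_a\mid a\in J\rangle,\langle A_a\mid a\in J\setminus u\rangle),$$
where $u$ is a finite subset of $J$, whose elements are said to be \emph{marked}.
For $a\in J$, let $\tp_p(a)$ be the least element of $u\cup\{b\}$ strictly above $a$,
and let $\bl_p(a):=\{a'\in J\cap a\mid\tp_p(a')=\tp_p(a)\}$.
We require, for all $a\in J$:
\begin{enumerate}
\item $f_a$ is a partial function from $\tp_p(a)$ to $a$ of size at most $a$. We denote its domain by $d_a$;
\item $d_{a'}\s d_a$ for all $a'\in\bl_p(a)$;
\item if $a\notin u$, then $A_a\in\mathcal U_a(d_a)$;
\item if $a\notin u$, then every $\nu\in A_a$ respects $(a',d_{a'})$ for all $a'\in\bl_p(a)$.
\end{enumerate}
We write $u^p,f^p_a,d^p_a,A^p_a$ for the components of $p$, and call $f^p:=\langle f^p_a\mid a\in J\rangle$ its \emph{Cohen part}.
\end{definition}

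Note that $\bl_p(a)$ is empty if $a$ is marked.
If a triple satisfies Clauses (1)--(3), then deleting from each $A_a$ the elements that violate Clause~(4) yields a condition,
by Lemma~\ref{respect}(2) and since $|J\cap a|<a$.
We call this operation \emph{pruning}.

\begin{definition}\label{order}
Let $p,q\in\mathbb P(J,b)$.
\begin{enumerate}
\item $q\le^*p$ iff $u^q=u^p$, $f^q_a\supseteq f^p_a$ for all $a\in J$, and $\nu\restriction d^p_a\in A^p_a$ for all $a\in J\setminus u^p$ and $\nu\in A^q_a$.
We then say that $q$ is a \emph{direct extension} of $p$.
\item For $a\in J\setminus u^p$ and $\nu\in A^p_a$, the \emph{one-step extension} $p+_a\nu$ is obtained from $p$ as follows:
\begin{itemize}
\item mark $a$, discard $A_a$, and replace $f_a$ by
$$f_a\oplus\nu:=\nu\cup(f_a\restriction(d_a\setminus\dom(\nu)));$$
\item for every $a'\in\bl_p(a)$, replace $f_{a'}$ by $f_{a'}\circ\nu^{-1}$ and, if $a'$ is unmarked, replace $A_{a'}$ by $\nu_*(A_{a'})$.
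\end{itemize}
\item $q\le p$ iff $q$ is reached from $p$ by finitely many direct extensions and one-step extensions.
\end{enumerate}
\end{definition}

Let us check that $p+_a\nu$ is a condition.
The elements of $\bl_p(a)$ now have top $a$, and their new domains $\nu[d_{a'}]$ are subsets of $a$.
Clause~(3) of Definition~\ref{poset} holds because $\nu$ respects $(a',d_{a'})$.
Clause~(4) holds because, if both $\nu$ and $\pi$ respect $(a'',d)$, then $\pi\circ\nu^{-1}$ respects $(a'',\nu[d])$.

Note that $p+_a\nu$ agrees with $p$ at all coordinates above $a$.
Consequently, if $q\le p$, then $f^q_a\supseteq f^p_a$ for every $a\in J$ above all elements of $u^q$.

\begin{lemma}\label{direct}
\begin{enumerate}
\item Suppose that $p$ is a condition and that, for each $a\in J$, $h_a\supseteq f^p_a$ is a partial function from $\tp_p(a)$ to $a$ of size at most $a$.
Then there is $q\le^*p$ with $f^q_a\supseteq h_a$ for all $a$, which agrees with $p$ on every initial segment of $J$ on which $h_a=f^p_a$.
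\item Suppose that $\mathcal R$ is a nonempty set of conditions with the same set $u$ of marked coordinates.
Suppose that for each $a\in J$, the functions $f^r_a$, $r\in\mathcal R$, are pairwise compatible,
and that the $a^{th}$ coordinate takes at most $a$ values on $\mathcal R$ if $a\in u$, and fewer than $a$ values if $a\notin u$.
Then $\mathcal R$ has a common direct extension $q$ with $f^q_a=\bigcup_{r\in\mathcal R}f^r_a$ for all $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Extend each $h_a$ by zeros to the union of the domains of $h_{a'}$, $a'\in\bl_p(a)\cup\{a\}$.
Pull $A^p_a$ back to the new domain, and prune.

(2) Let $A^q_a:=\{\nu\in\ob_a(d^q_a)\mid\forall r\in\mathcal R\,(\nu\restriction d^r_a\in A^r_a)\}$, and prune.
\end{proof}

We call the condition built in Clause~(2) the \emph{amalgam} of $\mathcal R$.
If $\mathcal R$ is a $\le^*$-decreasing sequence, and every coordinate in some initial segment of $J$ is eventually constant along it,
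then the amalgam takes the eventual values on that initial segment.

\begin{lemma}\label{normal}
Let $p\in\mathbb P(J,b)$.
\begin{enumerate}
\item If $q\le p$, then $q$ is a direct extension of a condition obtained from $p$ by one-step extensions at the coordinates in $u^q\setminus u^p$.
These coordinates may be taken in any prescribed order.
\item For every $a\in J\setminus u^p$, the set $\{p+_a\nu\mid\nu\in A^p_a\}$ is predense below $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) It is immediate from the definitions that if $p'\le^*p$ and $\nu\in A^{p'}_a$, then $p'+_a\nu\le^*p+_a(\nu\restriction d^p_a)$.
So all direct extensions may be postponed to the end.
It remains to swap two consecutive one-step extensions, say at $a<c$.
If $a\notin\bl_p(c)$, then they do not interact.
If $a\in\bl_p(c)$, then for all $\nu\in A^p_a$ and $\nu'\in A^p_c$,
$$(p+_a\nu)+_c\nu'=(p+_c\nu')+_a(\nu\circ\nu'^{-1}).$$
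Indeed, on both sides, the coordinates in $\bl_p(a)$ are transported by $\nu$, the coordinates in $(a,c)$ are transported by $\nu'$,
and the function at $a$ is $(f_a\oplus\nu)\circ\nu'^{-1}$.
Every two-step extension at $a$ and $c$, in either order, is of this form.

(2) Given $q\le p$, extend it so that $a$ is marked, and apply Clause~(1), taking $a$ first.
\end{proof}

For $a\in J$, write $p\restriction a$ and $p\setminus a$ for the restrictions of $p$ to $J\cap a$ and to $J\setminus a$, respectively.
The map $p\mapsto(p\restriction a,p\setminus a)$ is an isomorphism, with respect to both $\le$ and $\le^*$,
from the dense open set of conditions in which $a$ is marked to
$$\mathbb P(J\cap a,a)\times\{r\in\mathbb P(J\setminus a,b)\mid a\in u^r\}.$$
We denote its inverse by $(s,r)\mapsto s\cat r$.
Note that $\mathbb P(J\cap a,a)\s V_a$, since $\sup(J\cap a)<a$.

The next lemma is where the common target and the coherence of the embeddings are used.

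\begin{lemma}[Integration]\label{integration}
Suppose that $a\in J\setminus u^p$ and $d=d^p_a$, that $X\in\mathcal U_a(d)$ is a subset of $A^p_a$,
and that $s_\nu\le^*(p+_a\nu)\restriction a$ for each $\nu\in X$.
Then there is $q\le^*p$ such that, for all $\nu\in A^q_a$, we have $\nu\restriction d\in X$ and $(q+_a\nu)\restriction a=s_{\nu\restriction d}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{system}(2) and since $V_\Theta\s M_a$, $j_a$ maps $(\mathbb P(J\cap a,a),\le^*)$ to $(\mathbb P(J\cap a,\Theta),\le^*)$.
Say that a function $F$, defined almost everywhere on $\ob_a(e)$, \emph{represents} $j_a(F)(\mc_a(e))$.
By Lemma~\ref{respect}(1), for any condition $q$ in which $a$ is unmarked, the function $\nu\mapsto(q+_a\nu)\restriction a$ represents $q\restriction a$.

Let $s$ be represented by $\nu\mapsto s_\nu$. Then $s\le^*p\restriction a$ in $\mathbb P(J\cap a,\Theta)$.
Put $b':=\tp_p(a)$. If $b'<\Theta$, then $s\in V_{b'}$ by Lemma~\ref{system}(3). So, in any case, $s\in\mathbb P(J\cap a,b')$.
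Now define $q\le^*p$ with $q\restriction a=s$, as follows.
At each coordinate $c\geq a$ with $\tp_p(c)=b'$, extend $f^p_c$ by zeros to the set $\bigcup\{d^s_{a'}\mid a'\in\bl_p(a)\}$, which has size less than $a$.
Then pull back the measure one sets and prune.
The functions $\nu\mapsto(q+_a\nu)\restriction a$ and $\nu\mapsto s_{\nu\restriction d}$ both represent $s$, so they agree almost everywhere.
Shrink $A^q_a$ accordingly.
\end{proof}

Finally, we identify the object added by the forcing.
For $a\in u^p$, let $a=a_0<\dots<a_n$ enumerate $u^p\setminus a$, and put
$$t^p_a:=f^p_{a_0}\circ\dots\circ f^p_{a_n}.$$
This is a partial function from $b$ to $a$.

\begin{lemma}\label{threads}
If $q\le p$ and $a\in u^p$, then $t^q_a\supseteq t^p_a$.
\end{lemma}
\begin{proof}
This is clear for direct extensions and for one-step extensions below $a$.
A one-step extension by $\nu$ at $c>a$ replaces $f_{a_i}$ by $(f_{a_i}\circ\nu^{-1})\circ(f_c\oplus\nu)$ in the composition, where $a_i$ is the last marked coordinate below $c$.
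As $d_{a_i}\s\dom(\nu)$, this function extends $f_{a_i}$.
\end{proof}

So a generic filter $G$ yields functions $t_a:=\bigcup\{t^p_a\mid p\in G,\ a\in u^p\}$, for $a\in J$.

\section{The Prikry property and the cardinal structure}

We keep $J$ and $b$ as in the previous section, and assume that $J$ is nonempty.

\begin{lemma}[Capturing]\label{capture}
Suppose that $p\in\mathbb P(J,b)$, and that $\mathcal D$ is a family of at most $\min(J)$ open subsets of $\mathbb P(J,b)$.
Then there is $q\le^*p$ such that, for every $a\in J\setminus u^p$:
\begin{itemize}
\item[$(\star)_a$] for all $D\in\mathcal D$, $\nu\in A^q_a$ and $s\in\mathbb P(J\cap a,a)$, if $s\cat r\in D$ for some $r\le^*(q+_a\nu)\setminus a$, then $s\cat((q+_a\nu)\setminus a)\in D$.
\end{itemize}
\end{lemma}
\begin{proof}
We build a $\le^*$-decreasing sequence $\langle p^a\mid a\in J\setminus u^p\rangle$, where stage $a$ changes only coordinates $\geq a$.
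At stage $a$, let $p'$ be the amalgam of $p$ and the earlier conditions.
Let $r_0\in\mathbb P(J\setminus a,b)$ be obtained from $p'\setminus a$ by marking $a$ and discarding $A_a$.
By Lemma~\ref{direct}(2), $\le^*$ is $a^+$-closed below $r_0$.
For $r\le^*r_0$ and $\nu\in\ob_a(d^r_a)$, let $r\oplus\nu$ be the result of replacing $f^r_a$ by $f^r_a\oplus\nu$.

Say that $r$ \emph{settles} a triple $(D,\nu,s)$ iff either $s\cat(r\oplus\nu)\in D$, or there is no $r''\le^*r\oplus\nu$ with $s\cat r''\in D$.
This property is inherited by direct extensions of $r$.
It can also be achieved by a direct extension:
if $r''\le^*r\oplus\nu$ and $s\cat r''\in D$, then restoring the values of $f^r_a$ on $\dom(\nu)$ turns $r''$ into some $r'\le^*r$ with $r'\oplus\nu=r''$.
For a given $r$, there are at most $a$ triples.
So we may build a $\le^*$-decreasing sequence $\langle r_\zeta\mid\zeta\le a\rangle$, taking amalgams at limits,
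such that $r_{\zeta+1}$ settles all triples with $\nu\in\ob_a(d^{r_\zeta}_a)$.
Since $a$ is regular and the members of $\ob_a(d^{r_a}_a)$ have size less than $a$, $r_a$ settles all triples with $\nu\in\ob_a(d^{r_a}_a)$.

Let $p^a$ agree with $p'$ below $a$ and with $r_a$ from $a$ on, except that $a$ is unmarked and $A^{p^a}_a$ is the pullback of $A^{p'}_a$.
Then $p^a$ is a condition, and $p^a\le^*p'$.

Finally, let $q$ be the amalgam of $p$ and all the $p^a$'s.
It agrees with $p^a$ at coordinate $a$, so $(q+_a\nu)\setminus a\le^*r_a\oplus\nu$ for all $\nu\in A^q_a$.
This gives $(\star)_a$.
\end{proof}

Call an open set $D\s\mathbb P(J,b)$ \emph{saturated} iff, whenever $a\in J\setminus u^r$ and $r+_a\nu\in D$ for all $\nu\in A^r_a$, we have $r\in D$.

\begin{lemma}\label{prikry}
If $D$ is saturated, then every condition $p$ has a direct extension $q$ such that either $q\in D$, or no extension of $q$ is in $D$.
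\end{lemma}
\begin{proof}
Let $q_0\le^*p$ be given by Lemma~\ref{capture} for $\{D\}$.
Call a condition \emph{bad} iff it has no direct extension in $D$. We may assume that $q_0$ is bad.

\begin{claim}
Suppose that $a\in J\setminus u^p$, and that $r$ is bad and is obtained from $q_0$ by one-step extensions at coordinates below $a$.
Then $r+_a\nu$ is bad for almost every $\nu\in A^{q_0}_a$.
\end{claim}
\begin{proof}
Suppose not. We have $(r+_a\nu)\setminus a=(q_0+_a\nu)\setminus a$.
So, by $(\star)_a$, for almost every $\nu$ there is $s_\nu\le^*(r+_a\nu)\restriction a$ such that $s_\nu\cat((r+_a\nu)\setminus a)\in D$.
By Lemma~\ref{integration}, there is $r'\le^*r$ such that $r'+_a\nu\in D$ for all $\nu\in A^{r'}_a$.
As $D$ is saturated, $r'\in D$, so $r$ is not bad.
\end{proof}

For each $a$, there are fewer than $a$ conditions $r$ as in the claim.
Shrink $A^{q_0}_a$ to a measure one set that works for all of them, and let $q$ be the resulting condition.
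By Lemma~\ref{normal}(1), every extension of $q$ is a direct extension of a condition obtained from $q_0$ by one-step extensions that are taken from the shrunken sets, in increasing order of coordinates.
By induction on the number of steps, any such condition is bad. So no extension of $q$ is in $D$.
\end{proof}

\begin{cor}\label{upper}
Suppose that $c=\min(J)$, and let $\mathbb U:=\{r\in\mathbb P(J,b)\mid c\in u^r\}$.
\begin{enumerate}
\item $\mathbb U$ adds no new subsets of $c$.
\item If $\mu$ is regular and $J\s\mu$, then $\mathbb U$ forces that $\cf(\mu)>c$.
\end{enumerate}
\end{cor}
\begin{proof}
On $\mathbb U$, the ordering $\le^*$ is $c^+$-closed.
By Lemma~\ref{normal}(2), the set of conditions that force a given sentence is saturated.
So, by Lemma~\ref{prikry}, every sentence is decided by a direct extension, and Clause~(1) follows.
If $\dot\alpha$ is a name for an ordinal below $\mu$, then the set of conditions that force $\dot\alpha$ to be below some specific $\beta<\mu$ is dense.
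It is also saturated, since $|A^r_a|\le a<\mu$.
So $\dot\alpha$ is bounded by a direct extension, and Clause~(2) follows.
\end{proof}

We now define our final poset. Put $\mathbb S:=\add(\omega,\min(I))$, and let
$$\mathbb Q_\Omega:=\mathbb S\times\mathbb P(I,\Theta),\qquad \mathbb Q_c:=\mathbb S\times\mathbb P(I\cap c,c)\quad(c\in I).$$
We use the notation of the previous section for conditions in these posets, referring to their second component.
For $c<c'$ in $I\cup\{\Omega\}$, a dense open part of $\mathbb Q_{c'}$ factors as $\mathbb Q_c\times\mathbb U$, with $\mathbb U$ as in Corollary~\ref{upper}.
So a $\mathbb Q_{c'}$-generic $G$ induces a $\mathbb Q_c$-generic $G_c$.
For $c\in I$, write
$$\bar c:=\sup((I\cap c)\cup\{\omega\}).$$
Thus $\bar c<c$, and exactly one of the following holds:
\begin{itemize}
\item $c=\min(I)$ and $\mathbb Q_c\cong\mathbb S$;
\item $\bar c\in I$, and $\mathbb Q_c$ is equivalent to $\mathbb Q_{\bar c}\times\add(\bar c^+,c)$;
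\item $\bar c$ is a singular limit point of $I$.
\end{itemize}

\begin{lemma}\label{factor}
Let $c<c'$ be in $I\cup\{\Omega\}$, and let $G$ be $\mathbb Q_{c'}$-generic.
\begin{enumerate}
\item $|\mathbb Q_c|\le c$, and $\mathbb Q_c$ has the $\bar c^{++}$-cc, both in $V$ and in any extension by a $c$-closed poset.
\item Every subset of $c$ in $V[G]$ belongs to $V[G_c]$.
\item If $\mu$ is regular in $V$ and $I\cap c'\s\mu$, then $\cf(\mu)>c$ in $V[G]$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{direct}(2), two conditions of $\mathbb P(I\cap c,c)$ with the same marked coordinates and compatible Cohen parts are compatible.
A Cohen part has size at most $\bar c$, and its values are below $\bar c$. As $2^{\bar c}=\bar c^+$, Clause~(1) follows.
For the other clauses, force with $\mathbb U$ first, and then with $\mathbb Q_c$.
A nice $\mathbb Q_c$-name for a subset of $c$ is coded by a subset of $c$, so it lies in $V$ by Corollary~\ref{upper}(1).
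Clause~(3) follows from Corollary~\ref{upper}(2) and $|\mathbb Q_c|\le c$.
\end{proof}

\begin{theorem}\label{arithmetic}
Let $G$ be $\mathbb Q_\Omega$-generic. Then, in $V[G]$:
\begin{enumerate}
\item all cofinalities up to $\Omega$ are preserved, and $\Omega$ is inaccessible;
\item the uncountable strong limit cardinals below $\Omega$ are exactly the limit points of $I$;
\item if $\lambda<\Omega$ is a limit point of $I$, then $2^\lambda=\min(I\setminus\lambda)$, which is weakly inaccessible.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) By Lemma~\ref{factor}(3), $\Omega$ is regular. By Lemma~\ref{factor}(1,2), $\Omega$ and all other limit points of $I$ are strong limit cardinals.
Next, let $\mu<\Omega$ be regular and uncountable in $V$, and put $c:=\min(I\setminus\mu)$, so that $\bar c<\mu\le c$.
It suffices to show that $\mu$ is regular in $V[G_c]$.
This is clear if $c=\min(I)$, and it follows from the chain condition if $\mu\geq\bar c^{++}$. So let $\mu=\bar c^+$.

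$\br$ If $\bar c\in I$, then $\mu$ is preserved by $\add(\bar c^+,c)$, and then by $\mathbb Q_{\bar c}$, which has size at most $\bar c$.

$\br$ If $\bar c$ is singular, then $\cf(\mu)\geq\bar c$ in $V[G_c]$ by Lemma~\ref{factor}(3). As $\bar c$ is singular, it follows that $\cf(\mu)=\mu$.

(3) Put $c:=\min(I\setminus\lambda)$. Counting nice $\mathbb Q_c$-names gives $2^\lambda\le c$.
For the converse, consider the functions $t_a$, $a\in I\cap c$, given by $G_c$.
It suffices to show that the partial functions $a\mapsto t_a(\alpha)$, for $\alpha<c$, are pairwise distinct.
Given $p\in\mathbb P(I\cap c,c)$ and $\alpha<\beta<c$, pick $a\in I\cap c$ above $u^p$.
By Lemma~\ref{direct}(1), we may assume that $\alpha,\beta\in d^p_a$.
Almost every $\nu\in A^p_a$ has $\alpha$ and $\beta$ in its domain, and for such a $\nu$, $p+_a\nu$ forces that $t_a(\alpha)=\nu(\alpha)\neq\nu(\beta)=t_a(\beta)$.

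(2) Suppose that $\chi<\Omega$ is an uncountable limit cardinal which is not a limit point of $I$, and put $c:=\min(I\setminus\chi)$. Then $\bar c^+<\chi\le c$.
In each of the three cases listed before Lemma~\ref{factor}, $2^{\bar c^+}\geq c$ holds in $V[G]$; in the last case, this is by Clause~(3).
So $\chi$ is not a strong limit.
\end{proof}

\section{Simultaneous stationary reflection}

Most instances of reflection in $V[G]$ will follow directly from $\R(\Theta)$.
The exceptions are the first two successors of a limit point of $I$, which we treat now.

\begin{theorem}\label{critical}
Suppose that $c\in I$, that $\lambda:=\bar c$ is singular, and that $\mu\in\{\lambda^+,\lambda^{++}\}$.
Let $\sigma<\lambda$ and $0<\tau<\cf(\lambda)$.
Then $\mathbb Q_c$ forces that any $\tau$ many stationary subsets of $E^\mu_{\le\sigma}$ reflect simultaneously.
\end{theorem}
\begin{proof}
Recall that $\mathbb Q_c$ preserves cofinalities below $\Omega$.
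Suppose that $p_*\in\mathbb Q_c$ forces that $\langle\dot S_i\mid i<\tau\rangle$ is a sequence of stationary subsets of $E^\mu_{\le\sigma}$.
We shall find an extension of $p_*$ which forces that they reflect simultaneously.
Put $J:=I\cap c$. We may assume that $p_*$ has a marked coordinate above $\sigma$ and $\tau$.

For $k\in J$, let $\mathbb C_k$ be the full-support product, over $a\in J\setminus k$, of the posets of partial functions from $c$ to $a$ of size at most $a$.
Write $\mathbb C:=\mathbb C_{\min(J)}$, so that $f^p\in\mathbb C$ for every $p\in\mathbb Q_c$.
For $k\le l$ in $J$, we identify $\mathbb C_l$ with the set of conditions of $\mathbb C_k$ that are trivial below $l$.
Then $\mathbb C_k$ is the product of $\mathbb C_l$, which is $l^+$-closed, and a poset which has the $l$-cc even after forcing with $\mathbb C_l$.
This has two consequences.
\begin{itemize}
\item[(i)] For every $\mathbb C_k$-name for an ordinal below $\mu$, every condition in $\mathbb C_l$ has an extension in $\mathbb C_l$ that forces, in $\mathbb C_k$, a specific bound below $\mu$ for this name.
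\item[(ii)] $\mathbb C_k$ forces that $\cf(\mu)>l$. As $l$ was arbitrary, $\lambda$ is singular, and $\mathbb C_k$ has the $\lambda^{++}$-cc, $\mu$ remains regular after forcing with $\mathbb C_k$.
\end{itemize}

Let $R_k:=\{r\in\mathbb P(J\setminus k,c)\mid u^r=\{k\}\}$.
The conditions in $\mathbb Q_c$ whose last marked coordinate is $k$ are those of the form $s\cat r$, with $s\in\mathbb Q_k$ and $r\in R_k$.
For $i<\tau$, define a $\mathbb C_k\times\mathbb Q_k$-name
$$\dot T^k_i:=\{(\check\alpha,(f^r,s))\mid\alpha\in E^\mu_{\le\sigma},\ r\in R_k,\ s\in\mathbb Q_k,\ s\cat r\Vdash_{\mathbb Q_c}\check\alpha\in\dot S_i\}.$$
As $|\mathbb Q_k|<\mu$, every club in $\mu$ in the extension by $\mathbb C_k\times\mathbb Q_k$ contains a club from the extension by $\mathbb C_k$.
So we may fix a $\mathbb C_k$-name $\dot C_k$ for a club in $\mu$ such that $\mathbb C_k\times\mathbb Q_k$ forces:
\begin{itemize}
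\item[$(\dagger)$] for every $i<\tau$, if $\dot T^k_i$ meets $\dot C_k$, then $\dot T^k_i$ is stationary.
\end{itemize}

Our first task is to merge the clubs $\dot C_k$ into a single set in the extension by $\mathbb Q_c$.
Say that $h\in\mathbb C$ \emph{secures} $\alpha<\mu$ iff
$$h\restriction(J\setminus l)\Vdash_{\mathbb C_k}\check\alpha\in\dot C_k\quad\text{for all }k\le l\text{ in }J.$$
The set of ordinals secured by $h$ is closed in $\mu$.
If $h$ secures $\alpha$ and $h'_a\supseteq h_a$ for all large $a\in J$, then $h'$ secures $\alpha$ too,
because $h'\restriction(J\setminus l)$ extends $h\restriction(J\setminus l')$ for all large $l'$.
In particular, if $q\le p$ in $\mathbb Q_c$ and $f^p$ secures $\alpha$, then so does $f^q$.

\begin{claim}\label{secure} For all $h\in\mathbb C$ and $\beta<\mu$, some extension of $h$ secures an ordinal above $\beta$.
\end{claim}
\begin{proof}
We strengthen $h$ by recursion on $l\in J$, changing at stage $l$ only coordinates $\geq l$, and taking unions at limits.
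At stage $l$, we use (i) and the closure of $\mathbb C_l$ to arrange that, for some $\beta_l<\mu$ and every $k\le l$ in $J$,
the part from $l$ on forces in $\mathbb C_k$ that $\dot C_k$ meets $(\beta,\beta_l)$.
Coordinate $a$ is changed at most $|J\cap(a+1)|<a$ times, so this yields a condition $h^1\le h$. Put $\beta^1:=\sup_l\beta_l<\mu$.
Repeat with $(h^1,\beta^1)$ in place of $(h,\beta)$, and so on.
The union of the conditions $h^n$ secures $\sup_n\beta^n$.
\end{proof}

Let $\dot C$ be the $\mathbb Q_c$-name for the set of ordinals secured by $f^p$ for some $p$ in the generic filter.

\begin{claim}\label{club} $p_*$ forces that $\dot C$ is unbounded in $\mu$ and contains its limit points of cofinality at most $\sigma$.
\end{claim}
\begin{proof}
Let $p\le p_*$ and $\beta<\mu$.
By Claim~\ref{secure}, there is $h\le f^p$ securing some $\alpha>\beta$.
By Lemma~\ref{direct}(1), there is $q\le^*p$ with $f^q_a\supseteq h_a$ for all $a>\max(u^p)$. Then $q$ forces that $\alpha\in\dot C$.

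Next, suppose that $p\le p_*$ forces that $\alpha\in E^\mu_{\le\sigma}$ is a limit point of $\dot C$.
Fix a sequence $\langle\beta_\zeta\mid\zeta<\cf(\alpha)\rangle$ cofinal in $\alpha$.
We build a $\le^*$-decreasing sequence $\langle p_\zeta\mid\zeta\le\cf(\alpha)\rangle$, starting with $p$ and changing only coordinates above $\max(u^p)$.
As $\max(u^p)>\sigma$, we may take amalgams at limits.
Given $p_\zeta$, there is $q\le p_\zeta$ such that $f^q$ secures an ordinal in $(\beta_\zeta,\alpha)$.
For all $a>\max(u^q)$, we have $f^q_a\supseteq f^{p_\zeta}_a$.
So Lemma~\ref{direct}(1) gives $p_{\zeta+1}\le^*p_\zeta$ with $f^{p_{\zeta+1}}_a\supseteq f^q_a$ for all these $a$.
The Cohen part of $p_{\cf(\alpha)}$ secures cofinally many ordinals below $\alpha$, and hence it secures $\alpha$.
\end{proof}

It follows that, for every $i<\tau$, the open set
$$D_i:=\{q\le p_*\mid\text{for some }\alpha,\ q\Vdash\check\alpha\in\dot S_i\text{ and }f^q\text{ secures }\alpha\}$$
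is dense below $p_*$.
The next claim is the only place where the hypothesis $\tau<\cf(\lambda)$ is used in an essential way.

\begin{claim}\label{trace} There are $k\in J$, $s^*\in\mathbb Q_k$ and $r\in R_k$ such that $\bar k>\sigma,\tau$, $s^*\cat r\le p_*$,
and $(f^r,s^*)$ forces that $\dot T^k_i$ is stationary for every $i<\tau$.
\end{claim}
\begin{proof}
Put $k_0:=\max(u^{p_*})$, and write $p_*=s_0\cat r_0$ with $s_0\in\mathbb Q_{k_0}$.
Apply Lemma~\ref{capture} to $r_0$ and to the open sets $\{r'\mid s\cat r'\in D_i\}$, for $i<\tau$ and $s\in\mathbb Q_{k_0}$.
There are at most $k_0$ of these. We get $r_1\le^*r_0$, and put $q:=s_0\cat r_1$.

Let $G\ni q$ be $\mathbb Q_c$-generic.
For each $i<\tau$, pick an extension of $q$ in $G\cap D_i$ whose last marked coordinate $a_i$ is above $k_0$.
By Lemma~\ref{normal}(1), its part from $a_i$ on is a direct extension of $(q+_{a_i}\nu_i)\setminus a_i$ for some $\nu_i$.
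By $(\star)_{a_i}$, we may weaken this part to $(q+_{a_i}\nu_i)\setminus a_i$ and remain in $D_i$.
We thus get $q_i\le q$ in $G\cap D_i$ that agrees with $q$ above $a_i$.

As $\tau<\cf(\lambda)$, we may pick $k\in J$ above all the $a_i$'s.
By Lemma~\ref{normal}(2), for each $i<\tau$ there is $\pi_i\in A^q_k$ such that $q_i+_k\pi_i\in G$.
The last marked coordinate of this condition is $k$. So, by Lemma~\ref{threads}, its function at $k$ is $t_k\restriction d^q_k$, which does not depend on $i$.
Above $k$ it agrees with $q$.
Hence there is a single $r\in R_k$ such that, for every $i<\tau$, $q_i+_k\pi_i=s_i\cat r$ for some $s_i\in G_k$.

Since $s_i\cat r\in D_i$, there is $\alpha$ such that $(f^r,s_i)$ forces $\check\alpha\in\dot T^k_i\cap\dot C_k$.
By $(\dagger)$, $s_i$ belongs to the ground model set
$$Z_i:=\{s\in\mathbb Q_k\mid(f^r,s)\Vdash\text{``}\dot T^k_i\text{ is stationary''}\}.$$
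So $G_k$ meets $Z_i$ for every $i<\tau$.
Pick $s^*\in G_k$ that forces this, and such that $s^*\cat r\le q$.
Then every $Z_i$ is predense below $s^*$, as required.
\end{proof}

Fix $k$, $s^*$ and $r$ as in the claim, and put $\rho:=\bar k^{++}$, so that $\sigma,\tau<\rho<k$.
Let $H\ni f^r$ be $\mathbb C_k$-generic.
The poset $\mathbb C_k$ is $\rho$-tame, $\mu$ is regular in $V[H]$ by (ii), and $\mathbb Q_k$ has the $\rho$-cc in $V[H]$ by Lemma~\ref{factor}(1).
So, by $\R(\Theta)$, there is $\gamma\in E^\mu_\rho$ such that, over $V[H]$, $s^*$ forces that $\dot T^k_i\cap\gamma$ is stationary for every $i<\tau$.
Fix in $V$ a club $e\s\gamma$ of order-type $\rho$.

In $V[H]$, let $X$ be the set of triples $(i,\alpha,s)\in\tau\times(e\cap E^\mu_{\le\sigma})\times\mathbb Q_k$ for which there is $r'\in R_k$ such that $f^{r'}\in H$ and $s\cat r'\Vdash\check\alpha\in\dot S_i$.
Choose one such $r'$ for each member of $X$.
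As $|X|\le k$ and $\mathbb C_k$ is $k^+$-closed, both $X$ and the family of chosen conditions belong to $V$.
The Cohen parts of these conditions and of $r$ all lie in $H$, so they are pairwise compatible.
By Lemma~\ref{direct}(2), all these conditions have a common direct extension $r^*\le^*r$.

For $i<\tau$, consider the $\mathbb Q_k$-name $\dot X_i:=\{(\check\alpha,s)\mid(i,\alpha,s)\in X\}$, which is in $V$.
Over $V[H]$, it is a name for $\dot T^k_i\cap e$.
So $s^*$ forces that $\dot X_i$ is stationary in $\gamma$, over $V[H]$ and hence over $V$.
By Lemma~\ref{factor}(2), $\dot X_i$ remains stationary in the extension by $\mathbb Q_c$.
By the choice of $r^*$, the condition $s^*\cat r^*$ forces that $\dot X_i\s\dot S_i$.
Altogether, $s^*\cat r^*$ extends $p_*$ and forces that all the $\dot S_i$'s reflect at $\gamma$.
\end{proof}

\begin{theorem}\label{everywhere}
Let $G$ be $\mathbb Q_\Omega$-generic, and work in $V[G]$.
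Suppose that $\sigma,\mu$ are infinite regular cardinals with $\sigma^+<\mu<\Omega$,
and that $\mathcal S$ is a collection of at most $\sigma$ stationary subsets of $E^\mu_{\le\sigma}$.
In case $\mu\in\{\lambda^+,\lambda^{++}\}$ for a singular strong limit $\lambda$, suppose also that $|\mathcal S|<\cf(\lambda)$.
Then $\mathcal S$ reflects simultaneously.
\end{theorem}
\begin{proof}
Put $c:=\min(I\setminus\mu)$, so that $\bar c<\mu\le c$.
By Lemma~\ref{factor}(2), it suffices to argue in $V[G_c]$. We go over the possible cases.

$\br$ If $c=\min(I)$, apply $\R(\Theta)$ with $\rho:=\sigma^+$, $\mathbb C$ trivial and $\mathbb Q:=\mathbb S$.

$\br$ If $\mu>\bar c^{++}$, apply $\R(\Theta)$ with $\rho:=\max\{\sigma^+,\bar c^{++}\}$, $\mathbb C$ trivial and $\mathbb Q:=\mathbb Q_c$.

$\br$ If $a:=\bar c$ is in $I$ and $\mu=a^{++}$, apply $\R(\Theta)$ with $\rho:=a^+$, $\mathbb C:=\add(\rho,c)$ and $\mathbb Q:=\mathbb Q_a$.

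$\br$ If $a:=\bar c$ is in $I$ and $\mu=a^+$, then $\sigma<a$. Put $\rho:=\max\{\sigma^+,\bar a^{++}\}$, so that $\rho<a$.
Apply $\R(\Theta)$ with the $\rho$-tame poset $\mathbb C:=\add(a^+,c)$ and with $\mathbb Q:=\mathbb Q_a$.

$\br$ In the remaining case, $\lambda:=\bar c$ is a singular strong limit and $\mu\in\{\lambda^+,\lambda^{++}\}$.
As $\sigma$ is regular and $\sigma^+<\mu$, we have $\sigma<\lambda$. So Theorem~\ref{critical} applies.
\end{proof}

\section{Conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
Starting with a huge cardinal $\Theta$, pass to the extension $V$ given by Theorem~\ref{ground}.
Choose $\Omega$ and $I$ by Lemma~\ref{system}, and let $G$ be $\mathbb Q_\Omega$-generic over $V$.
By Theorem~\ref{arithmetic}, $\Omega$ is inaccessible in $V[G]$ and Clause~(1) holds below it.
Clause~(2) follows from Theorem~\ref{everywhere}.

For Clause~(3), let $\chi<\Omega$ be singular, and let $\mathcal S$ be a collection of fewer than $\cf(\chi)$ stationary subsets of $\chi^+$.
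Shrink each member of $\mathcal S$ to a stationary set on which the cofinality is constant.
Then there is a regular $\sigma<\chi$ such that $|\mathcal S|\le\sigma$ and $\bigcup\mathcal S\s E^{\chi^+}_{\le\sigma}$.
Now appeal to Theorem~\ref{everywhere} with $\mu:=\chi^+$.
\end{proof}

If $\square(\mu)$ holds, then every stationary subset of $\mu$ has two stationary subsets that do not reflect simultaneously (see \cite{HLH}).
So we also obtain:

\begin{cor}
Relative to a huge cardinal, it is consistent that $\square(\mu)$ fails for every regular $\mu\geq\aleph_2$, while $\sch$ fails at every singular strong limit cardinal.\qed
\end{cor}

\begin{remark}
In our model, every singular strong limit is a limit of weakly inaccessible cardinals. In particular, $\aleph_\omega$ is not a strong limit there.
We do not know whether $\REF$ is consistent with the statement that every singular cardinal $\lambda$ is a strong limit and $2^\lambda=\lambda^{++}$.
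Replacing the Cohen functions by L\'evy collapses is not enough for our argument:
the posets $\mathbb C_k$ would then collapse $\lambda^+$, and Claim~\ref{secure} would no longer be available.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BHU} O.~Ben-Neria, Y.~Hayut and S.~Unger, \emph{Stationary reflection and the failure of SCH}, arXiv:1908.11145.

\bibitem{BS} T.~Benhamou and D.~Sinapova, \emph{Stationary reflection and the failure of SCH at $\aleph_{\omega_1}$}, Trans. Amer. Math. Soc. (2026).

\bibitem{Cum} J.~Cummings, \emph{Iterated forcing and elementary embeddings}, in: Handbook of Set Theory, Springer, 2010, 775--883.

\bibitem{Eis} T.~Eisworth, \emph{Successors of singular cardinals}, in: Handbook of Set Theory, Springer, 2010, 1229--1350.

\bibitem{FW} M.~Foreman and W.~H.~Woodin, \emph{The generalized continuum hypothesis can fail everywhere}, Ann. of Math. (2) 133 (1991), 1--35.

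\bibitem{Git19} M.~Gitik, \emph{Blowing up the power of a singular cardinal of uncountable cofinality}, J. Symb. Log. 84 (2019).

\bibitem{Git22} M.~Gitik, \emph{Reflection and not SCH with overlapping extenders}, Arch. Math. Logic 61 (2022).

\bibitem{HLH} Y.~Hayut and C.~Lambie-Hanson, \emph{Simultaneous stationary reflection and square sequences}, J. Math. Log. 17 (2017).

\bibitem{Jir} S.~Jirattikansakul, \emph{Blowing up the power of a singular cardinal of uncountable cofinality with collapses}, Ann. Pure Appl. Logic 174 (2023).

\bibitem{Kan} A.~Kanamori, \emph{The Higher Infinite}, second edition, Springer, 2003.

\bibitem{Mag} M.~Magidor, \emph{Reflecting stationary sets}, J. Symb. Log. 47 (1982), 755--771.

\bibitem{Mer} C.~Merimovich, \emph{Prikry on extenders, revisited}, Israel J. Math. 160 (2007), 253--280.

\bibitem{PRS1} A.~Poveda, A.~Rinot and D.~Sinapova, \emph{Sigma-Prikry forcing I: The axioms}, arXiv:1912.03335.

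\bibitem{PRS2} A.~Poveda, A.~Rinot and D.~Sinapova, \emph{Sigma-Prikry forcing II: Iteration scheme}, J. Math. Log. 22 (2022).

\bibitem{PRS3} A.~Poveda, A.~Rinot and D.~Sinapova, \emph{Sigma-Prikry forcing III: Down to $\aleph_\omega$}, arXiv:2209.10501.

\bibitem{Sharon} A.~Sharon, \emph{Weak squares, scales, stationary reflection and the failure of SCH}, Ph.D. thesis, Tel Aviv University, 2005.

\bibitem{Sh108} S.~Shelah, \emph{On successors of singular cardinals}, in: Logic Colloquium '78, North-Holland, 1979, 357--380.

\bibitem{Sh351} S.~Shelah, \emph{Reflecting stationary sets and successors of singular cardinals}, Arch. Math. Logic 31 (1991), 25--53.

\bibitem{Sh794} S.~Shelah, \emph{Reflection implies the SCH}, Fund. Math. 198 (2008), 95--111.

\bibitem{Sol} R.~M.~Solovay, \emph{Strongly compact cardinals and the GCH}, in: Proceedings of the Tarski Symposium, Amer. Math. Soc., 1974, 365--372.

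\end{thebibliography}
\end{document}
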